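# The Strauss conjecture outside an obstacle in all dimensions, with sharp lifespans

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove small-data global existence for $\Box u=|u|^p$ above the Strauss exponent outside any smooth star-shaped obstacle, in every dimension $n\ge3$. At and below that exponent we prove the conjectured lower bounds for the lifespan. The critical bound is new even in $\mathbb R^n$ when $n\ge9$. The same conclusions hold outside every nontrapping obstacle, for all $n\ge2$, if the nonlinearity grows at most like $|u|^{n/(n-2)}$ for large $u$. In particular, the two-dimensional upper bounds of Lai, Liu, Wakasa and Wang are sharp for nontrapping obstacles, including their logarithm.

## 1. Introduction

Let $\mathcal O\subset\mathbb R^n$ be the closure of a smooth bounded open set, with $\Omega=\mathbb R^n\setminus\mathcal O$ connected. We allow $\mathcal O=\emptyset$ when $n\ge3$. Consider
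$$
\Box u=u_{tt}-\Delta u=F(u),\qquad u|_{\partial\Omega}=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1). \tag{1.1}
$$
The data are supported in a fixed ball $B_{R_0}$, and $\|(u_0,u_1)\|_{H^1_0\times L^2}\le\varepsilon$.

The Strauss exponent $p_c=p_c(n)$ is the positive root of $\gamma(p)=2+(n+1)p-(n-1)p^2$. Put $p_{\rm conf}=\frac{n+3}{n-1}$ and, for a small constant $c>0$,
$$
T_\varepsilon=\begin{cases}
\infty, & p>p_c,\\
\exp(c\,\varepsilon^{-p(p-1)}), & p=p_c,\\
c\,\varepsilon^{-2p(p-1)/\gamma(p)}, & p<p_c,\ \text{with } n\ge3 \text{ or } p\ge2,\\
c\,(\varepsilon^{-1}\log\varepsilon^{-1})^{(p-1)/(3-p)}, & n=2,\ p<2.
\end{cases}
$$

### Previous results

The tables in [LLWW] give a fuller history. To my knowledge, the best existing results are the following.

**In $\mathbb R^n$.** The subject began with John [J]. Global existence for $p_c<p\le p_{\rm conf}$ in all dimensions is due to Georgiev, Lindblad and Sogge [GLS]; see also Tataru [T]. The sharp subcritical lower bound in high dimensions is due to Lai and Zhou [LZ1]. At $p=p_c$, Takamura and Wakasa [TW] proved the upper bound for $n\ge4$. The matching lower bound was known only for $n\le8$ or for radial data (Lindblad and Sogge [LS]).

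**Global existence outside obstacles.** The exponent $p_c$ has been reached only for $n=4$ [DMSZ], $n=3$ [HMSSZ] and $n=2$ [SSW]. For $n\ge5$, where $p_c<2$, there are results for quadratic nonlinearities [MS, W], but none reaching $p_c$. The recent method of [AMW] is three-dimensional.

**Lifespans outside obstacles.** Sharp lower bounds were known for $n=3$, $2\le p<p_c$ [DZ, Y, W], and for $n=4$, $p=2$ [ZZ, W]. For $n=3$, $p=p_c$, the best was $\exp(c\varepsilon^{-2\sqrt2})$ [W], whereas $p(p-1)=2+\sqrt2$.

Upper bounds of the form $T_\varepsilon$, for $F=|u|^p$ and suitable data, were proved in [ZH] ($n\ge3$, $p<p_c$), [LZ2] ($n\ge5$, $p=p_c$), [SW] (balls, $n\ge3$) and [LLWW] ($n=2$).

### New results

A *solution* means a distributional solution of (1.1) with $(u,u_t)\in L^\infty_{\rm loc}([0,T);H_0^1\times L^2)$, supported in $|x|\le t+R_0$. Write $\partial=(\partial_t,\nabla)$.

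**Theorem 1.** *Let $n\ge3$, and let $\mathcal O$ be star-shaped or empty. Let $F(u)=\pm|u|^p$ or $\pm|u|^{p-1}u$, with $1<p\le\frac{n+2}{n-2}$. For small $\varepsilon$, (1.1) has a solution on $[0,T_\varepsilon)$ with $\sup_t\|\partial u(t)\|_2\lesssim\varepsilon$.*

*The solution is unique if $p\le\frac n{n-2}$. It is also unique if $p\le p_{\rm conf}$ and $\mathcal O$ is empty or strictly convex (with positive principal curvatures).*

**Theorem 2.** *Let $n\ge2$ and let $\mathcal O$ be nontrapping. Let $p>1$, with $p<p_{\rm conf}$ if $n\ge3$. Suppose*
$$
|F(u)|\lesssim|u|^p,\qquad |F(u)-F(v)|\lesssim(1+|u|+|v|)^{p_*-1}|u-v|, \tag{1.2}
$$
*where $p_*=\frac n{n-2}$, or $p_*>1$ is any finite number if $n=2$. For small $\varepsilon$, (1.1) has a unique solution on $[0,T_\varepsilon)$, and it lies in $C_tH^1_0\cap C^1_tL^2$.*

These theorems have the following consequences.

1. The existence part of the Strauss conjecture holds outside star-shaped obstacles for all $n\ge5$.
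2. In $\mathbb R^n$, the sharp critical lower bound holds in every dimension, without symmetry.
3. If $F$ is Lipschitz and $F(u)=O(|u|^p)$ near $0$ for some $p>p_c$, then small solutions are global outside any nontrapping obstacle, in any dimension. (Decrease $p$ if necessary.)
4. For $n=2,3,4$, Theorem 2 covers $|u|^p$ for every $1<p\le p_c$. For the flat metric, this proves the sharpness conjectured in [LLWW] for $n=2$, $2<p\le p_c$. It also shows that their logarithm for $p<2$ is a true effect of the obstacle.

Two questions are not settled here. One is the pure power $p>\frac n{n-2}$, $n\ge5$, for nontrapping obstacles that are not star-shaped. The other is uniqueness in the remaining cases of Theorem 1.

We use nontrapping only through the classical local energy decay [V, Me]; see also [K] for $n=2$. It states that a Dirichlet solution of $\Box v=0$ with data supported in a fixed ball satisfies, on each $\Omega_R=\Omega\cap B_R$,
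$$
\|(v,v_t)(t)\|_{H^1\times L^2(\Omega_R)}\lesssim d(t)\,\|(v,v_t)(0)\|_{H^1_0\times L^2}. \tag{1.3}
$$
Here $d(t)=(1+t)^{-2}$ for $n\ge3$, and $d(t)=(1+t)^{-1}\log^{-2}(2+t)$ for $n=2$.

### Method

The difficulty in high dimensions is that $F$ has fewer than two derivatives. Our estimates never differentiate $F$.

Far from the obstacle, we use a scale-invariant estimate for waves generated on a single light cone (Proposition 4). The use of conformal geometry and of the variable $t-|x|$ is inspired by [GLS, T, LZ1]. Our estimate allows exponents $q>p+1$, which avoids a logarithmic loss at $p=p_c$.

Near the obstacle, we apply Morawetz's identities [Mo] to the nonlinear equation itself. Their nonlinear errors involve only $|u|^{p+1}$, which the far-field norm controls.

**Notation.** Throughout,
$$
m=\tfrac{n-1}2,\qquad q_0=\tfrac{2(n+1)}{n-1},\qquad r=|x|,\qquad U=t-r.
$$
Sums over $K,R,S,\rho,\lambda$ are dyadic. The smooth radial cutoff $\chi_j\ge0$ equals $1$ for $r\le j$ and $0$ for $r\ge j+1$.

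## 2. Waves generated on a light cone

The forward fundamental solution in $\mathbb R^{1+n}$ is $E=c_n\chi_+^{-m}(t^2-|x|^2)$ for $t>0$, where $\chi_+^z(s)=s_+^z/\Gamma(z+1)$. We write $EG=E*G$.

Call $(a,q)$, with $1<a\le2\le q<\infty$, *admissible* if either $\max(a',q)<q_0$ or $n=a=2$. Put $\delta=1/a-1/q$. In both cases
$$
(m+1)\delta<1. \tag{2.1}
$$

The first lemma reduces to a convolution estimate of Littman's type [L].

**Lemma 3.** *Let $(a,q)$ be admissible. For $h\in C_c^\infty((0,\infty)\times\mathbb R^{n-1})$ supported in $\beta\sim B$, put*
$$
\mathcal Mh(\alpha,\xi)=\iint\chi_+^{-m}(\alpha-\beta|\xi-\eta|^2)\,h(\beta,\eta)\,\frac{d\beta}\beta\,d\eta .
$$
*Then, for all $A,B>0$,*
$$
\|\mathcal Mh\|_{L^q(\alpha\sim A;\ d\alpha\, d\xi/\alpha)}\lesssim B^{-m}(B/A)^{m\delta}\,\|h\|_{L^a(d\beta\, d\eta/\beta)} .
$$

*Proof.* Scaling $\alpha$ by $A$, $\beta$ by $B$, and $\xi,\eta$ by $(A/B)^{1/2}$ reduces to $A=B=1$. In the variables $\log\alpha,\log\beta$, the operator is then convolution on $\mathbb R^n$ of $\beta^{-m}h$ with
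$$
k(s,\zeta)=\psi(s)\chi_+^{-m}(e^s-|\zeta|^2),\qquad\psi\in C_c^\infty .
$$
This kernel has compact support. Modulo $C_c^\infty$, it equals $\psi_1\,\chi_+^{-m}(s-2\log|\zeta|)$ with $\psi_1\in C_c^\infty(\{\zeta\ne0\})$.

Write $\chi_+^{-m}=\phi_0+\sum_{\lambda\ge1}\lambda^m\phi(\lambda\,\cdot)$, where $\phi_0$ is smooth and $\hat\phi\in C_c^\infty(\mathbb R\setminus0)$. Put $k_\lambda=\psi_1\lambda^m\phi(\lambda(s-2\log|\zeta|))$. Then
$$
\|k_\lambda\|_\infty\lesssim\lambda^m,\qquad \|k_\lambda\|_2\lesssim\lambda^{m-1/2},\qquad\|\hat k_\lambda\|_\infty\lesssim\lambda^{-1}.
$$
The first two bounds are immediate. For the third, compute $\hat k_\lambda(z_0,z')$ in the variables $\tau=s-2\log|\zeta|$ and $\zeta$. If $|z_0|\ll\lambda$, the $\tau$-integral decreases rapidly in $\lambda$. If $|z_0|\gtrsim\lambda$, the $\zeta$-integral is $O(\lambda^{-m})$ by stationary phase, because the Hessian of $\log|\zeta|$ has eigenvalues $\pm|\zeta|^{-2}$. The $\tau$-integral then contributes $\lambda^{-1}$.

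By interpolation, convolution with $k_\lambda$ maps $L^{q_1'}\to L^{q_1}$ with norm $O(\lambda^{m-2(m+1)/q_1})$. This is summable for $2\le q_1<q_0$. Take $q_1=\max(a',q)$. Since $k$ has compact support, decomposition into unit cubes, Hölder's inequality and $\ell^a\subset\ell^q$ give the $L^a\to L^q$ bound.

If $n=a=2$, interpolate instead between $L^2\to L^2$ and $L^2\to L^\infty$. This gives the summable bound $\lambda^{-2/q}$. ∎

For $g\in C_c^\infty(\mathbb R^n\setminus0)$, let $\mathcal Tg=E\big(g(x)\,\delta_0(t-|x|)\big)$, where $\delta_0$ is the Dirac mass. The source lies in $L^1_tH^{-1}_x$, so $\mathcal Tg\in C_tL^2_x$. It vanishes for $U<0$. For $U>0$,
$$
\mathcal Tg(t,x)=c_n\int\chi_+^{-m}(Q)\,g(y)\,dy,\qquad Q=(t-|y|)^2-|x-y|^2. \tag{2.2}
$$
Indeed, when $U>0$, the condition $Q\ge0$ forces $t-|y|\ge|x-y|$. Also $y\cdot\nabla_yQ=r^2-t^2\ne0$ on $\{Q=0\}$, so the integral is well defined.

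Put $\omega(z)=\min(z^m,z^{m\delta})$.

**Proposition 4.** *Let $(a,q)$ be admissible and let $g$ be supported in $\rho\le|y|\le2\rho$. For all $S,R>0$,*
$$
R^{m-n/q}\|\mathcal Tg\|_{L^q(S\le U\le2S,\ R\le r\le2R)}\lesssim S^{1/q}\,\omega(\rho/S)\,\rho^{m+1-n/a}\|g\|_a .
$$

*Proof.* By scaling, take $\rho=1$. If $S\ge8$, then $Q\ge(t+r)(U-2|y|)\gtrsim RS$. Hence $|\mathcal Tg|\lesssim(RS)^{-m}\|g\|_1$, which suffices.

Let $S<8$. On the support of $\mathcal Tg$ we have $t+r\ge2$ and $t\ge1$. It is enough to prove, for $L\ge1$,
$$
L^m\Big(\frac1{SL^n}\iint_{U\sim S,\ t\sim L}|\mathcal Tg|^q\Big)^{1/q}\lesssim S^{-m\delta}\|g\|_a. \tag{2.3}
$$
If $R\ge1/4$, then $t\sim R$, and (2.3) is the claim. If $R<1/4$, then $S\sim t\sim1$. In that case apply (2.3) with an admissible pair $(a,\tilde q)$, where $\tilde q\ge\max(q,n/m)$, and use Hölder's inequality. Such a pair exists because $n/m<q_0$.

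*Coordinates.* After finite angular partitions and a rotation, both $x/|x|$ and $y/|y|$ stay away from $-e_n$. Set
$$
x^+=t+x_n\sim L,\quad \xi=\frac{x'}{x^+},\quad\alpha=\frac{t^2-r^2}{x^+}\sim S,\qquad y^+=|y|+y_n\sim1,\quad\eta=\frac{y'}{y^+}.
$$
Then $t-x_n=\alpha+x^+|\xi|^2$ and $|y|-y_n=y^+|\eta|^2$. Expanding $Q$ gives
$$
Q=(x^+-y^+)\,\alpha-x^+y^+|\xi-\eta|^2=(x^+-y^+)\big(\alpha-\beta|\xi-\eta|^2\big),\qquad\beta=\frac{x^+y^+}{x^+-y^+}.
$$
Moreover,
$$
\frac{dt\,dx}{SL^n}\sim\frac{dx^+}{L}\,\frac{d\alpha}\alpha\,d\xi,\qquad dy\sim dy^+d\eta,\qquad dy^+=\frac{y^+(x^+-y^+)}{x^+}\,\frac{d\beta}\beta .
$$

*Decomposition.* Only $y^+\le x^+$ contributes to (2.2). Decompose smoothly into pieces where $x^+-y^+\sim L/B$, with $B\gtrsim1$ dyadic.

Nothing is left at $y^+=x^+$. Indeed, the substitution $x^+-y^+=\lambda\tau$, $\eta=\xi+\lambda^{1/2}\zeta$ shows that the part with $x^+-y^+\lesssim\lambda$ is $O(\lambda)$ as $\lambda\to0$, at each fixed $(t,x)$.

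Fix $x^+$. On the $B$-th piece, $\beta\sim B$ and $dy^+\sim B^{-1}d\beta/\beta$. This piece therefore equals $\mathcal Mh$, where
$$
\|h\|_{L^a(d\beta\, d\eta/\beta)}\lesssim(B/L)^mB^{-1+1/a}\,g_B(x^+),\qquad g_B(x^+)=\|g\|_{L^a(x^+-y^+\sim L/B)}.
$$
By Lemma 3, its norm in $L^q(d\alpha\,d\xi/\alpha)$ is at most
$$
CL^{-m}S^{-m\delta}B^{m\delta-1+1/a}\,g_B(x^+).
$$
Now $g_B\le\|g\|_a$ and $\int g_B^a\,dx^+/L\lesssim B^{-1}\|g\|_a^a$. Hence $\|g_B\|_{L^q(dx^+/L)}\lesssim B^{-1/q}\|g\|_a$.

The piece thus contributes $O\big(S^{-m\delta}B^{(m+1)\delta-1}\|g\|_a\big)$ to (2.3). This is summable in $B$ by (2.1). ∎

**Corollary 5.** (i) *Let $(a,q)$ be admissible, and let $G\in L^a$ be supported in $\{U\ge0,\ \rho\le r\le2\rho\}$. Put*
$$
f(s)=\rho^{m+1-n/a}\|G(s+|y|,y)\|_{L^a_y}.
$$
*Then*
$$
\begin{aligned}
R^m(KR^n)^{-1/q}&\|EG\|_{L^q(K\le U\le2K,\ R\le r\le2R)}\\
&\lesssim\omega(\rho/K)\|f\|_{L^1(0,K)}+K^{-1/q}\sum_{0<S\le2K}S^{1-\delta}\omega(\rho/S)\,\|f\|_{L^a(K/2,2K)}.
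\end{aligned} \tag{2.4}
$$

(ii) *If $n\ge3$, $2<q<q_0$, and $G$ is supported in $1\le r\le4$, then*
$$
\|EG\|_{L^q(R\le r\le2R)}\lesssim R^{n/q-m}\|G\|_{L^2(\mathbb R^{1+n})}. \tag{2.5}
$$

*Proof.* By density, take $G\in C_c^\infty$. With $g_s(y)=G(s+|y|,y)$, we have
$$
EG(t,x)=\int\mathcal Tg_s(t-s,x)\,ds.
$$
Let $w_S$ be the part of this integral where $S\le U-s<2S$. Restrict $U$ to an interval of length $S$, and apply Minkowski's inequality, Proposition 4, and Hölder's inequality in $s$. Summing over such intervals, using $\ell^a\subset\ell^q$, gives
$$
R^{m-n/q}\|w_S\|_{L^q(R\le r\le 2R)}\lesssim S^{1-\delta}\omega(\rho/S)\|f\|_a. \tag{2.6}
$$
For (ii), take $a=2$ and $\rho\sim1$. Then (2.6) is summable over all $S$, since $(m+1)\delta<1<m+\delta$.

For (i), only $s\le2K$ contributes. Apply (2.6) to the part with $K/2\le s\le2K$. For $s<K/2$ we have $U-s\sim K$, and Proposition 4 applies directly. ∎

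## 3. The a priori estimate and the far region

After a translation and a dilation, $\mathcal O$ and the supports of the data lie in the open ball $B_1$. In the star-shaped case we also arrange that $x\cdot\nu\ge0$ on $\partial\mathcal O$, where $\nu$ is the outer normal of $\mathcal O$.

Shift the initial time to $t_0=20$, so that solutions are supported in $U\ge19$. Fix a finite $T\ge t_0+1$. Unless stated otherwise, time integrals run over $[t_0,T]$, and sources are extended by zero outside this interval.

Put $\kappa=m(p-1)-1$. Then $1/p-\kappa=\gamma(p)/(2p)$. Define
$$
D=\begin{cases}1,&p>p_c,\\(\log T)^{1/p},&p=p_c,\\T^{1/p-\kappa},&p<p_c,\end{cases}\qquad
\Theta=\begin{cases}T^{1/p-1/2}/\log T,&n=2,\ p<2,\\1,&\text{otherwise.}\end{cases}
$$
Note that $D,\Theta\gtrsim1$ and
$$
R^{-\kappa}\le D\,R^{-1/p}\qquad(1\le R\le T). \tag{3.1}
$$

**Proposition 6.** *Let $F$ be globally Lipschitz with $|F(u)|\le C_F|u|^p$, where $p>1$, and $p<p_{\rm conf}$ if $n\ge3$. Assume one of the following.*

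- **(S)** *$n\ge3$, and $\mathcal O$ is star-shaped or empty.*
- **(N)** *$\mathcal O$ is nontrapping, and $|F(u)|\le C_F|u|^{p_1}$ for some $p_1>1$ with $(n-2)p_1\le n$.*

*There are constants $c,C$, independent of $T$ and of the Lipschitz constant of $F$, such that*
$$
D\,(\varepsilon\Theta)^{p-1}\le c\quad\Longrightarrow\quad W:=\sup_{t_0\le t\le T}\|\partial u(t)\|_2\le C\varepsilon\Theta .
$$

For Lipschitz $F$, the solution exists globally in $C_t(H^1_0\times L^2)$, depends continuously on the data, and has propagation speed one. The multiplier identities below hold for data in $(H^2\cap H_0^1)\times H_0^1$. The resulting inequalities extend to all data by approximation.

We will construct a continuous seminorm $M\ge W$ on $C([t_0,T];H^1_0\times L^2)$ such that, whenever $M$ and $\varepsilon$ are below a fixed small constant,
$$
M\lesssim\varepsilon\Theta+D(M+\varepsilon)^p+(DM^{p+1})^{1/2}+M^{p_1}. \tag{3.2}
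$$
The last term is absent in case (S).

This implies Proposition 6. Multiply the data by a parameter in $[0,1]$. Then $M$ varies continuously and starts at $0$. For a suitable $C$ and small $c$, (3.2) improves $M\le2C\varepsilon\Theta$ to $M\le C\varepsilon\Theta$.

### The far-field norm

If $n\ge3$, fix $q$ with $p+1<q<\min(2p,q_0)$. This is possible because $p<p_{\rm conf}$. If $n=2$, take $q=2p$. In both cases put $a=q/p$. Then $(a,q)$ and $(2,q)$ are admissible.

For dyadic $K,R\ge1$, let
$$
Z_{K,R}=\{t_0\le t\le T,\ K\le U<2K,\ R\le r<2R\}.
$$
This set is empty unless $K,R\le T$. Define
$$
[w]_K=\sup_{R\ge1}R^m(KR^n)^{-1/q}\|w\|_{L^q(Z_{K,R})},\qquad\|w\|_X=\Big(\sum_KK[w]_K^p\Big)^{1/p}.
$$
Write $N=\|u\|_X$ and $c_K=K[u]_K^p$, so that $\sum_K c_K=N^p$. The pieces $F_{K,\rho}=1_{Z_{K,\rho}}F(u)$ satisfy
$$
\|F_{K,\rho}\|_a\lesssim K^{-1/a'}\rho^{n/a-mp}c_K,\qquad\|F_{K,\rho}\|_1\lesssim\rho^{m-\kappa}c_K. \tag{3.3}
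$$

**Lemma 7.** *If $|G|\lesssim1_{r\ge1}|u|^p$, then $\|EG\|_X\lesssim DN^p$.*

*Proof.* Use the pair $(a,q)$, so $\delta=(p-1)/q$. Since $q>p+1$,
$$
b:=m\delta=\frac{\kappa+1}q<\frac{\kappa+1}{p+1}\le\max(\kappa,1/p).
$$
For $n\ge3$, choose $\mu$ with $\max(b,1/p)<\mu<1-\delta$. This is possible by (2.1) and $q>p$. For $n=2$, take $\mu=1/2$. In both cases $b<\mu\le m$ and $\mu<1-\delta$.

Apply (2.4) to the part of $G$ in $\rho\le r<2\rho$. As in (3.3),
$$
\|f\|_{L^a(K,2K)}\lesssim\rho^{-\kappa}K^{-1/a'}c_K,\qquad\text{hence}\qquad\|f\|_1\lesssim\rho^{-\kappa}N^p.
$$
The quantity $S^{1-\delta}\min\{(\rho/S)^\mu,(\rho/S)^b\}$ increases geometrically with $S$. Therefore
$$
[EG]_K\lesssim N^p\sum_{1\le\rho\le T}\rho^{-\kappa}\min\{(\rho/K)^\mu,(\rho/K)^b\}.
$$
We bound the sum in three cases.

- If $p>p_c$, choose $\max(b,1/p)<\theta<\min(\kappa,\mu)$. The sum is $O(K^{-\theta})$.
- If $p=p_c$, then $b<\kappa=1/p<\mu$. The sum is $O(K^{-1/p})$.
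- If $p<p_c$, choose $\max(b,\kappa)<\theta<\min(1/p,\mu)$. The sum is $O(K^{-\theta}T^{\theta-\kappa})$.

Summing $K[EG]_K^p$ over $K\le T$ proves the lemma. ∎

### The potential energy

Let $P(t)=\int_\Omega|u|^{p+1}dx$. By Hölder's inequality,
$$
\iint_{Z_{K,R}}|u|^{p+1}\lesssim R^{-\kappa}K[u]_K^{p+1}\le R^{-\kappa}K^{-1/p}N^{p+1}.
$$
On $Z_{K,R}$ we have $t\le4KR$. So (3.1) gives
$$
\iint_{r\ge1}t^s|u|^{p+1}\,dx\,dt\lesssim DN^{p+1}\qquad(0\le s<1/p). \tag{3.4}
$$

Conservation of energy gives $W^2\lesssim\varepsilon^2+\sup_tP(t)$. Hardy's inequality, or Poincaré's if $n=2$, gives $\|u(t)\|_{H^1(\Omega_4)}\lesssim W$. Also $\|u(t)-u(t')\|_{H^1}\lesssim W$ for $|t-t'|\le1$. Hence, by Sobolev embedding,
$$
P(t)\lesssim W^{p+1}+\int_{r\ge1}|u(t')|^{p+1}dx.
$$
Averaging in $t'$ and using (3.4), we obtain
$$
W^2\lesssim\varepsilon^2+DN^{p+1}+W^{p+1}. \tag{3.5}
$$

## 4. Proof of (3.2) for $n\ge3$

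Since $p<q<2p$, we can fix $\sigma$ with
$$
\frac1p-\frac1q<\sigma<\min\Big(\frac1{2p},\frac1{a'}\Big).
$$
Put
$$
e(t)^2=\int_{\Omega_2}\big(|\partial u|^2+u^2\big)dx,\qquad\Lambda=\|t^\sigma e\|_{L^2_t},\qquad M=N+\Lambda+W.
$$
By (3.4) and Sobolev embedding on $\Omega_2$,
$$
\Pi:=\int t^{2\sigma}P\,dt\lesssim DN^{p+1}+W^{p-1}\Lambda^2\lesssim DM^{p+1}. \tag{4.1}
$$

### 4.1. The local energy controls the far field

The function $(1-\chi_1)u$ has zero Cauchy data, so
$$
(1-\chi_1)u=E\big((1-\chi_1)F(u)\big)+EG,\qquad G=2\nabla\chi_1\cdot\nabla u+(\Delta\chi_1)u.
$$
Apply (2.4) to $G$, with the pair $(2,q)$ and $\rho=1$. The sum over $S$ is bounded, and $\|f\|_{L^2(K,2K)}\lesssim K^{-\sigma}\Lambda$. Thus
$$
[EG]_K\lesssim\big(K^{1/2-m-\sigma}+K^{-1/q-\sigma}\big)\Lambda\lesssim K^{-1/q-\sigma}\Lambda .
$$
The same bound holds for $[\chi_1u]_K$, by the space-time embedding $H^1\subset L^q$ in dimension $n+1$, valid because $q<q_0$. Since $\sigma>1/p-1/q$, these bounds can be summed in $X$. Together with Lemma 7, this gives
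$$
N\lesssim\Lambda+DN^p. \tag{4.2}
$$
By (3.5) and (4.2), it remains only to bound $\Lambda$.

### 4.2. The conformal identity and case (S)

Let $\Phi(u)=\int_0^uF$. Multiplying the equation by $(t^2+r^2)u_t+2tru_r+2mtu$ and integrating gives
$$
\frac d{dt}\Big(\mathcal C-\int(t^2+r^2)\Phi(u)\Big)=-t\int_{\partial\Omega}(x\cdot\nu)|\partial_\nu u|^2+t\int\big((n-1)uF(u)-2(n+1)\Phi(u)\big), \tag{4.3}
$$
where
$$
\mathcal C(t)=\int\Big(\tfrac12(t^2+r^2)|\partial u|^2+2tru_ru_t+2mtuu_t-mu^2\Big)dx .
$$
Extend $u$ by zero to $\mathcal O$. Let $\tilde u_r=u_r+mu/r$, and let $\nabla_\theta$ be the gradient on the unit sphere. Integration by parts in $r$ gives
$$
\mathcal C=\int\Big(\frac{(t+r)^2}4(u_t+\tilde u_r)^2+\frac{(t-r)^2}4(u_t-\tilde u_r)^2+\frac{t^2+r^2}{2r^2}\big(|\nabla_\theta u|^2+m(m-1)u^2\big)\Big)dx. \tag{4.4}
$$
All terms are nonnegative, since $m\ge1$. The one-dimensional Hardy inequality for $r^mu$ gives $\int_{B_R}u^2/r^2\le4\int_{B_R}\tilde u_r^2$. Therefore
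$$
e(t)^2\lesssim I(t):=\int_{\Omega_{t/2}}\Big(|\partial u|^2+\frac{u^2}{r^2}\Big)dx\lesssim t^{-2}\mathcal C(t). \tag{4.5}
$$

In case (S), the boundary term in (4.3) is nonpositive. Hence
$$
e(t)^2\lesssim P(t)+t^{-2}\Big(\varepsilon^2+\int_{t_0}^tsP(s)\,ds\Big).
$$
Multiply by $t^{2\sigma}$ and integrate, using $2\sigma<1$. This gives $\Lambda^2\lesssim\varepsilon^2+\Pi$. With (4.1), this proves (3.2) in case (S).

### 4.3. Case (N)

We may assume $W\le1$. Put
$$
J=\varepsilon^2+\Pi+\int t^{2\sigma-1}e^2\,dt,\qquad\ell(t)=\|u(t)\|_{L^2(\Omega_4)}.
$$

**Step 1: the interior energy.** Subtract from (4.3) the identity for the multiplier $2t\chi_1ru_r$. The boundary terms cancel. All new terms are supported in $\Omega_2$ and have coefficients $O(t)$. Thus
$$
I(t)\lesssim P(t)+t^{-1}e(t)^2+t^{-2}\Big(\varepsilon^2+\int_{t_0}^ts\,(P+e^2)\,ds\Big).
$$
It follows that
$$
\int t^{2\sigma-1}I\,dt+\int_{T-1}^Tt^{2\sigma}I\,dt\lesssim J. \tag{4.6}
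$$
Fix $T'\in[T-1,T]$ with $(T')^{2\sigma}I(T')\lesssim J$.

**Step 2: the gradient in an annulus.** Let $\varphi_0(r)$ be smooth and nondecreasing, with $\varphi_0=0$ for $r\le1$, $\varphi_0=1$ for $r\ge4$, and $\varphi_0'>0$ on $[2,3]$. Put
$$
\varphi=t^{2\sigma}\varphi_0(r)\chi_1(4x/t),\qquad V=\varphi\,\frac xr,\qquad h=\tfrac12\operatorname{div}V.
$$
The equation gives
$$
\begin{aligned}
\frac d{dt}\int u_t(V\cdot\nabla u+hu)={}&-\int\Big(\varphi_ru_r^2+\frac{\varphi}{r^3}|\nabla_\theta u|^2\Big)+\frac12\int(\Delta h)u^2\\
&+\int u_t(V_t\cdot\nabla u+h_tu)+\int h\,\big(uF(u)-2\Phi(u)\big).
\end{aligned}
$$
We estimate the terms as follows.

- On $r\le t/4$ the first integrand is nonnegative. On $2\le r\le3$ it is $\gtrsim t^{2\sigma}|\nabla u|^2$.
- On $4\le r\le t/4$ we have $\Delta h=-m(n-3)t^{2\sigma}r^{-3}\le0$. On $r\le4$ we have $|\Delta h|\lesssim t^{2\sigma}$.
- The first two integrals over $t/4\le r\le t/2$, and the whole third integral, are $O(t^{2\sigma-1}I)$.
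- The last integral is $O(t^{2\sigma}P)$, and the quantity differentiated on the left is $O(t^{2\sigma}I)$.

Integrating up to $T'$ and using (4.6) gives
$$
\int_{t_0}^{T'}t^{2\sigma}\|u\|^2_{H^1(2<r<3)}\,dt\lesssim J+\|t^\sigma\ell\|_2^2. \tag{4.7}
$$

**Step 3: from the annulus to the boundary.** Apply Duhamel's formula and (1.3) to $\chi_2u$. Since $H^1\subset L^{2p_1}$,
$$
e(t)\lesssim\varepsilon d(t)+\int_{t_0}^td(t-s)\Big(\|u(s)\|_{H^1(2<r<3)}+W^{p_1-1}e(s)\Big)ds.
$$
Convolution with $d$ is bounded on $L^2(t^{2\sigma}dt)$, because $(1+t)^\sigma d\in L^1$. With (4.7), this controls $e$ on $[t_0,T']$.

For $T'\le t\le T$, use the energy inequality on the shrinking domains $\Omega_{2+t-s}$, $T'\le s\le t$. On these domains $\|F(u)\|_2\lesssim\|u\|_{H^1}$, so Gronwall's inequality gives $e(t)^2\lesssim I(T')$. Altogether,
$$
\Lambda\lesssim J^{1/2}+\|t^\sigma\ell\|_2+W^{p_1-1}\Lambda. \tag{4.8}
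$$

**Step 4: the lower-order term.** Let $w=E(1_{r\ge2}F(u))$ and $\mathcal A=\{1\le r\le4\}$. The dual of (2.5), with exponent $a'\in(2,q_0)$ and time reversed, combines with (3.3) to give
$$
\|EF_{K,\rho}\|_{L^2(\mathbb R\times\mathcal A)}\lesssim\rho^{n/a'-m}\|F_{K,\rho}\|_a\lesssim K^{-1/a'}\rho^{-\kappa}c_K.
$$
We use this for $t\le20(K+\rho)$, where $t^\sigma\lesssim(K\rho)^\sigma$. For larger $t$ and $x\in\mathcal A$, the kernel is $O(t^{-2m})$, so
$$
|EF_{K,\rho}|\lesssim t^{-2m}\rho^{m-\kappa}c_K\lesssim t^{-1}\rho^{-\kappa}c_K.
$$
Since $\sigma<\min(1/a',1/2,1/p)$, these two bounds and (3.1) give
$$
\|t^\sigma w\|_{L^2([t_0,T]\times\mathcal A)}\lesssim\sum_{K,\rho\le T}\rho^{\sigma-\kappa}c_K\lesssim DN^p. \tag{4.9}
$$

The function $v=u-(1-\chi_1)w$ satisfies the Dirichlet condition, has the same data as $u$, and solves
$$
\Box v=1_{r<2}F(u)-2\nabla\chi_1\cdot\nabla w-(\Delta\chi_1)w. \tag{4.10}
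$$
The right side is supported in $r\le2$. Its $H^{-1}(\Omega)$ norm is $\lesssim W^{p_1-1}e+\|w\|_{L^2(\mathcal A)}$.

Let $\Delta_D$ be the Dirichlet Laplacian. By (1.3), the self-adjoint operator
$$
\chi_4\,\frac{\sin(t\sqrt{-\Delta_D})}{\sqrt{-\Delta_D}}\,\chi_4
$$
maps $L^2\to H_0^1$ with norm $O(d(t))$. By duality it maps $H^{-1}\to L^2$ with the same bound. Duhamel's formula and (4.9) now give
$$
\|t^\sigma\ell\|_2\lesssim\varepsilon+DN^p+W^{p_1-1}\Lambda. \tag{4.11}
$$

**Step 5: conclusion.** For any $\tau>t_0$,
$$
\int t^{2\sigma-1}e^2\,dt\le\tau^{-1}\Lambda^2+C_\tau W^2.
$$
Fix $\tau$ large enough to absorb the first term into the left side of (4.8). Then (4.1), (4.8) and (4.11) give
$$
\Lambda\lesssim\varepsilon+W+(DM^{p+1})^{1/2}+DM^p+M^{p_1}.
$$
With (3.5) and (4.2), this proves (3.2). ∎

## 5. Proof of (3.2) for $n=2$

Here $a=2$, $q=2p$ and $\kappa=(p-3)/2$. We take $M=N+W$.

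Put $\kappa_1=\kappa$ if $p\le p_c$. Otherwise fix $\kappa_1$ with $1/p<\kappa_1<\min(\kappa,1/2)$. In all cases $\kappa_1\le\kappa$, $\kappa_1<1/2$, and $\sum_{K\le T}K^{1-p\kappa_1}\lesssim D^p$.

For functions on $[t_0,T]$, let
$$
\|h\|_Y=\sup_KK^{\kappa_1}\|h\|_{L^2(K,2K)}.
$$
Split the convolution $d*h(t)=\int_{t_0}^td(t-s)h(s)\,ds$ at $s=t/2$. Since $d\in L^1\cap L^2$ and $d(t)\lesssim1/t$,
$$
\|d*h\|_Y+\sup_{t\le T}t^{\kappa_1}|d*h(t)|\lesssim\|h\|_Y. \tag{5.1}
$$
If $G$ is supported in $2\le r\le3$ and $\|G(t)\|_2\le h(t)$, then (2.4) gives
$$
[EG]_K\lesssim\sum_{K'\lesssim K}(K'/K)^{1/2}\|h\|_{L^2(K',2K')}\lesssim K^{-\kappa_1}\|h\|_Y. \tag{5.2}
$$

### 5.1. The linear solution

Let $u_L$ solve the linear Dirichlet problem for all $t\ge t_0$, with the data of $u$. We claim that
$$
[u_L]_K\lesssim\frac{\varepsilon K^{-1/2}}{\log(2K)},\qquad\text{and hence}\qquad\|u_L\|_X\lesssim\varepsilon\Theta. \tag{5.3}
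$$
For $\chi_2u_L$ this follows from (1.3) and Sobolev embedding. The remaining part is $(1-\chi_2)u_L=EG$, where $G$ is supported in $2\le r\le3$ and $\|G(t)\|_2\lesssim\varepsilon d(t)$.

We first show that $\iint G=0$, the integral being taken over all time. Take $\phi\in C_c^\infty(\{3<r<4\})$ with $\int\phi=1$. Since $E=(2\pi)^{-1}(t^2-r^2)_+^{-1/2}$, dominated convergence gives
$$
\frac1{\log\tau}\int_{t_0}^\tau\!\!\int\phi\,EG\,dx\,dt\longrightarrow\frac1{2\pi}\iint G\qquad(\tau\to\infty).
$$
The double integral on the left is bounded, by (1.3). So $\iint G=0$.

For bounded $K$, (5.3) follows from (5.2). For large $K$, split $G$ at time $\sqrt K$. By the first inequality in (5.2), the later part contributes $O(\varepsilon K^{-1/2}/\log K)$.

The earlier part has $L^1$ norm $O(\varepsilon)$. Its integral is $O(\varepsilon/\log K)$, because $\iint G=0$. For $(s,y)$ in its support and $(t,x)\in Z_{K,R}$,
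$$
E(t-s,x-y)=E(t,x)\big(1+O(K^{-1/2})\big),\qquad E(t,x)\lesssim(KR)^{-1/2}.
$$
This proves (5.3).

### 5.2. The wave returning to the obstacle

Let $w=E(1_{r\ge2}F(u))$. We claim that
$$
\big\|\,\|w(t)\|_{H^1(B_2)}\big\|_Y\lesssim N^p. \tag{5.4}
$$
For $t\le2K$, only the pieces $G=F_{K',\rho}$ with $K'+\rho\le2K$ contribute. Since $\kappa_1\le\kappa$ and $\kappa_1<1/2$, it suffices to show
$$
\|EG\|_{L^2(K,2K;\,H^1(B_2))}\lesssim(\rho/K)^{1/2}\log(2+K/\rho)\,\rho^{-\kappa}c_{K'}. \tag{5.5}
$$
If $K\ge10(K'+\rho)$, the kernel and its gradient are $O(1/K)$. Then (5.5) follows from the $L^1$ bound in (3.3).

Otherwise $K'+\rho\sim K$, so $\min(\rho,K')/K'\sim\rho/K$. By (3.3), $\|G\|_2\lesssim(K'\rho)^{-1/2}\rho^{-\kappa}c_{K'}$. By Poincaré's inequality, it is therefore enough to bound the gradient and the mean of $EG$ on $B_2$, in $L^2$ over $K\le t\le2K$, by a constant times
$$
\log(2+K/\rho)\,\big(\rho\min(\rho,K')\big)^{1/2}\|G\|_2. \tag{5.6}
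$$

*The gradient.* We use the one-dimensional resolvent argument of [KPV]. Take the Fourier–Laplace transform in $t$ and the Fourier transform in $x_2$. Then $\partial_1E$ becomes convolution in $x_1$ with $-\frac12\operatorname{sgn}(x_1)e^{-z|x_1|}$, where $\operatorname{Re}z\ge0$. By Plancherel's theorem,
$$
\sup_{x_1}\|\partial_1EG\|_{L^2_{t,x_2}}\le\tfrac12\int\|G\|_{L^2_{t,x_2}}\,dx_1\lesssim\rho^{1/2}\|G\|_2 .
$$
The derivative $\partial_2$ is treated symmetrically. This bound is dominated by (5.6).

*The mean.* The standard decay of two-dimensional free waves gives
$$
\int_{B_2}E(\tau,x-y)\,dx\lesssim\langle\tau-|y|\rangle^{-1/2}\langle\tau+|y|\rangle^{-1/2}.
$$
With $\Psi(z)=\int|G(z-|y|,y)|\,dy$, it follows that
$$
\Big|\int_{B_2}EG(t,x)\,dx\Big|\lesssim\int_{|t-z|\lesssim K}\langle t-z\rangle^{-1/2}(|t-z|+\rho)^{-1/2}\,\Psi(z)\,dz.
$$
This convolution kernel has $L^1$ norm $O(\log(2+K/\rho))$.

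The integrand defining $\Psi(z)$ is supported where $|y|\sim\rho$ and $z-2|y|\in[K',2K']$. That set has measure $O(\rho\min(\rho,K'))$. The Cauchy–Schwarz and Young inequalities now give the bound (5.6). This proves (5.4).

### 5.3. Conclusion

Let $v=u-u_L-(1-\chi_1)w$. It is a Dirichlet solution of (4.10) with zero data. Put $h(t)=\|\Box v(t)\|_2$. By (1.3),
$$
\|v(t)\|_{H^1(\Omega_3)}\lesssim d*h(t).
$$
Also $\|F(u)\|_{L^2(\Omega_2)}\lesssim W^{p-1}\|u\|_{H^1(\Omega_2)}$. So (1.3), (5.1) and (5.4) give
$$
\|h\|_Y\lesssim N^p+W^{p-1}\big(\varepsilon+N^p+\|h\|_Y\big).
$$
For small $W$, this yields $\|h\|_Y\lesssim(M+\varepsilon)^p$.

The function $(1-\chi_2)v$ is a free wave with source in $2\le r\le3$, so (5.2) applies to it. For $\chi_2v$, use Sobolev embedding and the pointwise bound in (5.1). Together these give $[v]_K\lesssim K^{-\kappa_1}\|h\|_Y$, and hence $\|v\|_X\lesssim D(M+\varepsilon)^p$.

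With (5.3) and Lemma 7, we get
$$
N\lesssim\varepsilon\Theta+D(M+\varepsilon)^p.
$$
Combined with (3.5), this proves (3.2). Proposition 6 is now proved in all cases. ∎

## 6. Proofs of Theorems 1 and 2

For $j\ge1$, let $F_j(u)=F\big(\max(-j,\min(u,j))\big)$. Each $F_j$ is globally Lipschitz, and $|F_j(u)|\lesssim|u|^p$ uniformly in $j$. Under (1.2), we also have $|F_j(u)|\lesssim|u|^{p_1}$ with $p_1=\min(p,p_*)$. Let $u_j$ be the corresponding global solutions.

**Uniform bounds when $p<p_{\rm conf}$ or $n=2$.** For small $\varepsilon$, the condition $D(\varepsilon\Theta)^{p-1}\le c$ holds for every finite $T\le t_0+T_\varepsilon$, provided the constant in $T_\varepsilon$ is small. To see this, use $1/p-\kappa=\gamma(p)/(2p)$ and, when $n=2$ and $p<2$, the identity
$$
D\,\Theta^{p-1}=T^{3-p}(\log T)^{1-p}.
$$
Proposition 6 therefore bounds $\|\partial u_j(t)\|_2$ uniformly in $j$.

**Uniform bounds in Theorem 1 when $p\ge p_{\rm conf}$.** Here the conformal identity alone suffices. Write $u=u_j$. The function $\psi=r^mu$ is supported in $t-r\ge1$, and Hardy's inequality gives
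$$
\int\psi^2\,dr\le4\int(t-r)^2\psi_r^2\,dr.
$$
So (4.4) gives $\|\psi\|^2_{H^1(\mathbb R\times\mathbb S^{n-1})}\lesssim\mathcal C$. Apply Sobolev embedding on this cylinder for $r\ge t/2$. For $r\le t/2$, apply it on the ball and use (4.5). The result is
$$
\int|u|^{s+1}dx\lesssim t^{-m(s-1)}\,\mathcal C^{(s+1)/2},\qquad1\le s\le\tfrac{n+2}{n-2}. \tag{6.1}
$$
In particular $t^2P\lesssim\mathcal C^{(p+1)/2}$, since $m(p-1)\ge2$.

If $p>p_{\rm conf}$, then (6.1) with $s=p$ makes the last term of (4.3) integrable in time. If $p=p_{\rm conf}$, its integrand vanishes for $|u|\le j$, by homogeneity. It is therefore $O(|u|^{2n/(n-2)})$, and we use (6.1) with $s=\frac{n+2}{n-2}$.

In both cases $\mathcal C_*=\sup_{t\le T}\mathcal C$ satisfies
$$
\mathcal C_*\lesssim\varepsilon^2+\mathcal C_*^{(p+1)/2}+\mathcal C_*^{n/(n-2)}.
$$
The continuity argument gives $W^2\lesssim\mathcal C_*\lesssim\varepsilon^2$, uniformly in $T$ and $j$.

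**Existence.** On compact time intervals, the $u_j$ have a common bounded support and uniformly bounded energy. By the Rellich and Arzelà–Ascoli theorems, a subsequence converges to some $u$, both in $C_tL^2$ and almost everywhere. The functions $F_j(u_j)$ are bounded in $L^{(p+1)/p}$, so they converge to $F(u)$ in $L^1$. Thus $u$ is a solution with the same energy bound.

**Uniqueness.** Under (1.2), the map $F:H^1_0\to L^2$ is Lipschitz on bounded sets. Every solution therefore lies in $C_tH^1_0\cap C^1_tL^2$, and uniqueness follows from the energy inequality. This covers Theorem 2, and Theorem 1 for $p\le\frac n{n-2}$.

Finally, let $n\ge3$, $p\le p_{\rm conf}$, and let $\mathcal O$ be empty or strictly convex. Dirichlet solutions $z$ with zero data and bounded support satisfy, locally in time, the Strichartz estimate
$$
\|z\|_{L^{q_0}_{t,x}}\lesssim\|\Box z\|_{L^{q_0'}_{t,x}}.
$$
In the convex case this is due to Smith and Sogge [SS].

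Solutions of (1.1) lie locally in $L^{q_0}_{t,x}$, since $q_0<\frac{2n}{n-2}$. The difference $z=u-\tilde u$ of two solutions satisfies
$$
|\Box z|\lesssim(|u|+|\tilde u|)^{p-1}|z|.
$$
The coefficient lies locally in $L^{(n+1)/2}_{t,x}$, because $(p-1)\frac{n+1}2\le q_0$. Hölder's inequality on successive short time intervals gives $z=0$. ∎
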